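\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exas}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tU}{\widetilde U}
\newcommand{\tV}{\widetilde V}

\begin{document}

\title[Classification of Leavitt path algebras of finite graphs]{One isomorphism question governs the classification of Leavitt path algebras of finite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any field, let $L_2$ be the Leavitt algebra $L_K(1,2)$, and let $L_{2-}$ be its Cuntz splice. We prove that every Morita equivalence between purely infinite simple Leavitt path algebras of finite strongly connected graphs lifts to Toeplitz extensions. This leads to our main result, a classification of the Leavitt path algebras of all finite graphs, up to Morita equivalence and up to isomorphism, in which the only remaining unknown is whether $L_2\cong L_{2-}$. If these two algebras are not isomorphic, then $L_K(E)$ and $L_K(F)$ are Morita equivalent exactly when $E$ and $F$ are related by in-splitting, out-splitting and collapsing. If they are isomorphic, the same holds once the Cuntz splice is added to this list. We do not decide which case occurs. It follows that the algebraic Kirchberg--Phillips question is equivalent to its smallest instance. In either case the classification differs from that of graph $C^*$-algebras: two graphs with three vertices can have isomorphic $C^*$-algebras although their Leavitt path algebras are not Morita equivalent over any field.
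\medskip

\textbf{Mathematics Subject Classifications}: 16S88, 16D90, 37B10

\textbf{Key words}: Leavitt path algebra; Morita equivalence; Cuntz splice.
\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

The Leavitt path algebras $L_K(E)$, where $E$ is a directed graph and $K$ is a field, go back to Abrams and Aranda Pino \cite{AAP} and to Ara, Moreno and Pardo \cite{AMP}. They are the algebraic counterparts of graph $C^*$-algebras. Accounts of the subject can be found in \cite{A,AAS,CH}.

A central problem is to read off from finite graphs $E$ and $F$ whether $L_K(E)$ and $L_K(F)$ are isomorphic, or Morita equivalent. Abrams, Louly, Pardo and Smith \cite{ALPS} showed that the moves which generate flow equivalence in symbolic dynamics preserve the Morita equivalence class. Abrams and Nam \cite{AN} used one such move, collapsing, to show that a unital algebra Morita equivalent to some $L_K(E)$ is itself a Leavitt path algebra. For graph $C^*$-algebras, Eilers, Restorff, Ruiz and S\o rensen \cite{ERRS3} found a complete list of moves. It has two more entries, the Cuntz splice and Move~(P). They left open whether either one preserves the Morita equivalence class of the Leavitt path algebra.

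The best known case is the \emph{algebraic Kirchberg--Phillips question} \cite{AALP}: does $(K_0,[1])$ classify the purely infinite simple Leavitt path algebras of finite graphs? By \cite{ALPS} only the sign of $\det(I-A_E)$ is at issue, and a priori this sign could matter always, never, or only for some graphs \cite{A}. The smallest test case is the pair $L_2$, $L_{2-}$. It has not been known whether this case decides the others, in either direction. An isomorphism $L_2\to L_{2-}$ gives a positive answer if it satisfies an additional hypothesis \cite{ALPS}, or if it lifts to certain Cohn path algebras. The latter result is due to Ruiz \cite{Ruiz}, who asked whether such a lift exists. Related problems have been settled for homotopy equivalence \cite{CM}, for $*$-isomorphism of $L_2$ and $L_{2-}$ over $\Z$ \cite{JS}, and for graded Morita equivalence \cite{BD}.

We show that, over any field, the test case decides the classification for all finite graphs, simple or not (Theorem \ref{main}). If $L_2\not\cong L_{2-}$, then the moves of \cite{ALPS,AN} account for all Morita equivalences. If $L_2\cong L_{2-}$, then these moves and the Cuntz splice do so. In each case we also classify up to isomorphism. Thus the sign matters either always or never (Corollary \ref{KP}). We do not determine whether $L_2\cong L_{2-}$, but several conclusions do not depend on this. Move~(P) does not preserve Morita equivalence, and the converses of the Abrams--Tomforde conjectures fail for finite graphs (Theorem \ref{counter}). Isomorphisms do lift, as Ruiz asked (Corollary \ref{unimod}).

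The new ingredient is a rigidity property of arbitrary isomorphisms, with no assumption on gradings or involutions (Proposition \ref{bounded}). We prove it with almost invariant subspaces, an idea adapted from the theory of ends of groups \cite{DD} and related to Efimov's formal neighborhood of infinity \cite{Ef}. The passage from matrices to moves rests on Boyle's factorization theorem \cite{Boyle}, in the manner of \cite{BH,ERRS2}. The comparison of one splice with two in Proposition \ref{splice} is Cuntz's argument; see \cite{Ror,ERRS1,Ruiz}.

We now fix notation and recall the facts we need. Throughout, $K$ is a field and graphs $E=(E^0,E^1,s,r)$ are finite. A vertex is a \emph{sink} if it emits no edge, and \emph{regular} otherwise. Vertices count as paths of length $0$. The algebra $L(E)=L_K(E)$ is generated by pairwise orthogonal idempotents $v\in E^0$ and elements $e,e^*$ $(e\in E^1)$, subject to
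\[
s(e)e=e=er(e),\quad r(e)e^*=e^*=e^*s(e),\quad e^*f=\delta_{e,f}r(e),\quad v=\sum_{s(e)=v}ee^*,
\]
the last relation being imposed at regular vertices. It is $\Z$-graded and is spanned by the elements $\alpha\beta^*$, where $\alpha,\beta$ are paths. The paths are linearly independent and span the path algebra $KE$.

We write $\proj L$ for the category of finitely generated projective right $L$-modules. A \emph{Morita equivalence} is a $K$-linear equivalence of such categories; see Remark \ref{rings} for equivalences of rings. For a list $a=(a_1,\dots,a_k)$ of vertices, put $P_a=\bigoplus_i a_iL(E)$.

\begin{rem}\label{modules}
By the defining relations, a right $L(E)$-module is the same thing as a family of vector spaces $(M_v)_{v\in E^0}$ with a linear bijection $M_v\to\bigoplus_{s(e)=v}M_{r(e)}$ for each regular $v$. The functor $M\mapsto M_v$ is represented by $vL(E)$.
\end{rem}

Let $A_E$ be the adjacency matrix, let $E^\circ$ be $E$ with a loop added at each sink, and put $D_E=I-A_{E^\circ}$. Matrices act on row vectors. The \emph{components} of $E$ are its maximal strongly connected subgraphs. They form a poset, with $c\geq d$ if there is a path from $c$ to $d$. A set of vertices is \emph{hereditary} if no edge leaves it.

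\begin{defn}
A graph is \emph{irreducible} if it is strongly connected, has an edge, and is not a single cycle. A graph is \emph{tidy} if each of its components is of one of three types: a sink, a single loop, or an irreducible graph.
\end{defn}

\begin{thm}[\cite{AMP}, {\cite[Chapters 2, 3 and 6]{AAS}}]\label{AMPthm}
Let $M_E$ be the abelian monoid generated by $E^0$, with relations $v=\sum_{s(e)=v}r(e)$ for regular $v$.
\begin{enumerate}
\item The map $v\mapsto[vL(E)]$ identifies $M_E$ with the monoid of isomorphism classes in $\proj L(E)$. So every object is isomorphic to some $P_a$, and $K_0(L(E))=\coker D_E$.
\item $M_E$ is separative. So two generators in $\proj L(E)$ with the same class in $K_0$ are isomorphic.
\item If $E$ is tidy, the order ideals of $M_E$ correspond to the hereditary subsets of $E^0$.
\item If $E$ is irreducible, then $L(E)$ is purely infinite simple and $M_E\setminus\{0\}$ is a group isomorphic to $\coker D_E$.
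\end{enumerate}
\end{thm}

\begin{defn}
To \emph{out-split} a regular vertex $v$, partition $s^{-1}(v)$ into nonempty sets $\mathcal E_1,\dots,\mathcal E_k$. Replace $v$ by vertices $v_1,\dots,v_k$, let $v_i$ emit $\mathcal E_i$, and replace each edge ending at $v$ by one copy ending at each $v_i$. \emph{In-splitting} is the same operation with the directions reversed; we allow it at regular vertices which receive an edge. To \emph{collapse} a regular vertex $v$ carrying no loop, delete $v$ and its edges, and add an edge $s(e)\to r(f)$ for each path $ef$ with $r(e)=v$. These moves generate \emph{move equivalence}, written $\sim_M$.

Let $E_2$ be the graph with vertices $v_1,v_2$ and adjacency matrix $\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$. The \emph{Cuntz splice} $E_-$ of $E$, at a vertex $u$ in an irreducible component, is the disjoint union of $E$ and $E_2$ together with edges $u\to v_1$ and $v_1\to u$. Adding this move gives \emph{Cuntz move equivalence}, written $\sim_C$. Let $E_{2-}$ be the splice of $E_2$ at $v_1$, and put $L_2=L(E_2)\cong L_K(1,2)$ and $L_{2-}=L(E_{2-})$.
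\end{defn}

These two relations agree with those of the same names in \cite{ERRS2,ERRS3}. Move equivalent graphs have Morita equivalent Leavitt path algebras \cite[Section 2]{AN}. For a collapse at $v$ we use the equivalence which, in Remark \ref{modules}, eliminates $M_v$ by substitution and keeps the other spaces. Repeated collapsing produces a graph with a loop at every regular vertex, called totally looped in \cite{AN}. Such a graph is tidy.

\section{Lifting a Morita equivalence to extensions by sinks}

The goal of this section is Theorem \ref{lifting}, and the plan is as follows. The path algebra $KE$ fails to be a left ideal of $L(E)$ only by finite-dimensional errors. This property survives any isomorphism, and it forces two presentations of the same algebra to have comparable path algebras. The spaces of paths on which the Toeplitz extensions act can then be identified up to finite-dimensional subspaces.

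In this section $E$ and $F$ are irreducible. Put $L=L(E)$ and $R=KE$, and let $J$ be the ideal of $R$ generated by the edges. Since $1=\sum_{|\beta|=n}\beta\beta^*$, we have
\[
B_n:=\sum_{|\beta|=n}R\beta^*=\{x\in L\mid xJ^n\subseteq R\}.
\]
These left $R$-modules increase with $n$, and their union is $L$.

\begin{defn}
A subspace $X\subseteq L$ is \emph{almost invariant} if $(X+aX)/X$ is finite-dimensional for every $a\in L$. A linear map $f\colon X\to L$ on such a subspace is \emph{almost linear} if, for every $a\in L$, the subspace $\{x\in X\mid ax\in X,\ f(ax)=af(x)\}$ has finite codimension in $X$.
\end{defn}

Both notions depend only on the algebra $L$, and it suffices to test them on generators $a$. Maps of finite rank are almost linear, as are sums and composites of almost linear maps.

\begin{exas}\label{basic}
The space $R$ is almost invariant, since $e^*R\subseteq R+Ke^*$. Right multiplication $m_y$ by any $y\in L$ is almost linear. For a path $\beta$, define $\partial_\beta\colon R\to R$ by $\partial_\beta(\gamma\beta)=\gamma$, and by $0$ on paths not ending in $\beta$. It commutes with the generators of $L$ on paths longer than $\beta$, so it is almost linear.

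Choose a linear functional $\lambda$ on $L$ which vanishes in nonzero degrees and equals $1$ at each vertex. Put $\pi(x)=\sum_\alpha\lambda(\alpha^*x)\alpha$, where $\alpha$ runs over all paths. The sum is finite, and $\pi$ is a projection of $L$ onto $R$. It is almost linear, because
\[
\pi(vx)=v\pi(x),\quad \pi(ex)=e\pi(x)+\lambda(ex)s(e),\quad \pi(e^*x)=e^*\pi(x)-\lambda(s(e)x)e^*.
\]
Hence $\pi_n(x)=\sum_{|\beta|=n}\pi(x\beta)\beta^*$ is an almost linear projection of $L$ onto $B_n$.
\end{exas}

\begin{lem}\label{maps}
Let $f\colon R\to L$ be almost linear.
\begin{enumerate}
\item $f(R)\subseteq B_n$ for some $n$.
\item Suppose that $f(R)$ is an infinite-dimensional subspace of $R$, and let $u\in E^0$. Then there is an almost linear $g\colon R\to R$ such that $Ru$ lies in the sum of $gf(R)$ and a finite-dimensional space.
\end{enumerate}
\end{lem}

\begin{proof}
Define $\delta$ on paths by $\delta(v)=f(v)$ and $\delta(e\mu)=f(e\mu)-ef(\mu)$. Its values span a finite-dimensional space $\Delta$. By telescoping, $f$ differs by a map of finite rank from the linear map $f_0$ given on paths by
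\[
f_0(\alpha)=\sum_{\alpha=\gamma\mu}\gamma\,\delta(\mu).
\]
Since $f_0(R)\subseteq R\Delta$, part (1) follows.

In (2) we have $\Delta\subseteq R$. So $f_0$ is a possibly infinite linear combination of operators $m_\nu\partial_\mu$, where $\nu$ runs over paths of length at most some $\ell$. As $f_0$ has infinite rank, $\partial_\beta f_0\neq0$ for some path $\beta$ of length $\ell$. Now $\partial_\beta m_\nu$ equals $\partial_{\beta'}$ if $\beta=\beta'\nu$, and is zero otherwise. Therefore $\partial_\beta f_0=\sum_\mu c_\mu\partial_\mu$ for scalars $c_\mu$, not all zero.

Choose a shortest $\mu$ with $c_\mu\neq0$, and put $v=s(\mu)$. For each path $\alpha$ ending at $v$, the element $\partial_\beta f_0(\alpha\mu)$ is $c_\mu\alpha$ plus a combination of shorter paths. By induction on length, $m_v\partial_\beta f_0$ maps $R$ onto $Rv$. If $\kappa$ is a path from $u$ to $v$, then $\partial_\kappa(Rv)=Ru$. Take $g=\partial_\kappa m_v\partial_\beta$.
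\end{proof}

The next lemma uses that $E$ is not a cycle. It fails for the subspace $K[x^{-1}]$ of $K[x,x^{-1}]$.

\begin{lem}\label{meets}
If $X\subseteq L$ is almost invariant and infinite-dimensional, then some $X\cap B_n$ is infinite-dimensional.
\end{lem}

\begin{proof}
Suppose not. Replacing $X$ by $\sum_vvX$ adds only finitely many dimensions, so we may assume that $vX\subseteq X$ for all vertices $v$. Let $c=\dim\big(X+\sum_eeX\big)/X$.

Fix $n$, and put $Y=X\cap B_n$ and $d_v=\dim vY$. Since $eY\subseteq B_n$ for all edges $e$, we have $\dim\big(Y+\sum_eeY\big)/Y\leq c$. The sum $\sum_{s(e)=v}eY$ is direct, its terms have dimensions $d_{r(e)}$, and it meets $Y$ inside $vY$. Hence
\[
\sum_wA_E(v,w)\,d_w\leq d_v+c\qquad(v\in E^0).
\]
By the Perron--Frobenius theorem there is a strictly positive row vector $\xi$ with $\xi A_E=\rho\xi$ and $\rho>1$. So $(\rho-1)\sum_v\xi_vd_v\leq c\sum_v\xi_v$. This bounds $\dim Y$ independently of $n$, and thus $X$ is finite-dimensional, a contradiction.
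\end{proof}

\begin{prop}\label{bounded}
Identify $L(F)$ with $L$ by any $K$-algebra isomorphism, and let $R'$, $J'$, $B_n'$ be the analogues of $R$, $J$, $B_n$ for $F$. Then $R'\subseteq B_n$ and $R\subseteq B_n'$ for some $n$. The space $N=R'J^n$ has the following properties.
\begin{enumerate}
\item $J^n\subseteq N\subseteq R$.
\item Each $J'^aN$ contains some $J^b$, and each $J^b$ contains some $J'^aN$.
\item For $v\in E^0$, the left $R'$-module $Nv$ is isomorphic to a nonzero finite direct sum of modules $R'w$ with $w\in F^0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{meets}, some $R'\cap B_k$ is infinite-dimensional. Let $\pi'\colon L\to R'$ be the projection of Example \ref{basic} for $F$. The almost linear map $\pi'\pi_k\colon R'\to R'$ is the identity on $R'\cap B_k$, so it has infinite rank. Let $u\in F^0$. Lemma \ref{maps}(2), applied to $F$, gives an almost linear $g$ such that, up to a finite-dimensional space, $R'u$ lies in
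\[
g\pi'(B_k)=\sum_{|\beta|=k}g\pi'm_{\beta^*}(R).
\]
By Lemma \ref{maps}(1), applied to $E$, this space lies in some $B_n$. Hence $R'\subseteq B_n$ for large $n$, and symmetrically $R\subseteq B_n'$. Property (1) follows.

Any right $R$-submodule $X$ of $L$ with $XL=L$ contains some $J^b$: write $1=\sum x_iy_i$ with $x_i\in X$ and $y_i\in B_b$. This applies to $X=J'^aN$. The same observation for $F$ shows that $J^bJ'$ contains some $J'^a$. Then $J'^aN\subseteq J^bJ'N\subseteq J^bN\subseteq J^b$. This proves (2).

Finally, $Nv$ is a nonzero submodule of the projective left $R'$-module $B_n'$. Over a path algebra, a submodule of a projective module is a direct sum of modules $R'w$ \cite[Section 5]{Green}. The sum is finite, because $N/J'N$ is finite-dimensional by (1) and (2).
\end{proof}

\begin{defn}
A \emph{sink extension} of $E$ is a graph $G$ obtained by adding a set $Z$ of sinks and some edges from $E^0$ to $Z$, so that every $z\in Z$ receives an edge. Then $L(E)$ is the quotient of $L(G)$ by the ideal generated by $Z$.

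Let $H$ be a sink extension of $F$ with the same set $Z$. A Morita equivalence from $L(G)$ to $L(H)$ \emph{lifts} a Morita equivalence $\Phi$ from $L(E)$ to $L(F)$ if it sends $zL(G)$ to $zL(H)$ for all $z\in Z$ and induces $\Phi$ on the quotients, both up to isomorphism.
\end{defn}

The left module $W_z=L(G)z$ has the paths ending at $z$ as a basis. Deleting the last edge $h$ of each nontrivial path gives
\[
W_z=Kz\oplus\bigoplus_{r(h)=z}Rs(h).
\]
Give $W_z$ the topology in which the subspaces $\bigoplus_hJ^bs(h)$ are basic neighborhoods of $0$. They have finite codimension. Each $a\in L$ acts continuously, by left multiplication, on a sufficiently small one.

Suppose that $L(F)=L$, and let $W_z'=L(H)z$. We call $W_z$ and $W_z'$ \emph{commensurable} if there is a linear homeomorphism between open subspaces $O\subseteq W_z$ and $O'\subseteq W_z'$ which commutes with each $a\in L$ near $0$. This is an equivalence relation. Given such a homeomorphism, put $d_z=\dim W_z/O-\dim W_z'/O'$.

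\begin{lem}\label{link}
Suppose that $W_z$ and $W_z'$ are commensurable for all $z\in Z$. Then the identity of $L$ lifts to a Morita equivalence from $L(G)$ to $L(H)$ which sends $[1]$ to $[1]+\sum_zd_z[z]$ in $K_0$. If all $d_z$ vanish, it lifts to an isomorphism.
\end{lem}

\begin{proof}
Identify $O$ with $O'$ for each $z$. Let $\mathcal T$ be the algebra of pairs $(a,(t_z)_{z\in Z})$, where $a\in M_2(L)$ and $t_z$ is a linear endomorphism of $W_z\oplus W_z'$ agreeing with $a$ near $0$. The two summands give idempotents $p,p'\in\mathcal T$ with $p+p'=1$.

An element of $L(G)$ acts on $W_z$, and near $0$ it acts as its image in $L$ does; this is clear on generators. So we have a homomorphism $L(G)\to p\mathcal Tp$ compatible with the surjections onto $L$. The kernel of $L(G)\to L$ has a basis consisting of the $\alpha\beta^*$ with $r(\alpha)=r(\beta)\in Z$. These act as matrix units, so the kernel maps bijectively onto the set of families of endomorphisms of the $W_z$ vanishing near $0$. Hence $L(G)\cong p\mathcal Tp$, and likewise $L(H)\cong p'\mathcal Tp'$.

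For fixed $z$, all rank one idempotents on $W_z\oplus W_z'$ which vanish near $0$ are equivalent in $\mathcal T$. They include $z\in L(G)$ and $z\in L(H)$. If $d_z\geq0$, extend the identification $O'=O$ to an injection $W_z'\to W_z$, whose image has codimension $d_z$, and choose a left inverse. If $d_z<0$, do the same in the other direction. These maps give
\[
p\mathcal T\oplus\bigoplus_{d_z<0}(z\mathcal T)^{-d_z}\ \cong\ p'\mathcal T\oplus\bigoplus_{d_z>0}(z\mathcal T)^{d_z},
\]
by an isomorphism whose image in $M_2(L)$ is an off-diagonal matrix unit. So $p$ and $p'$ are full, and all the assertions follow.
\end{proof}

We can now prove the lifting theorem.

\begin{thm}\label{lifting}
Let $E$ and $F$ be irreducible, let $\Phi$ be a Morita equivalence from $L(E)$ to $L(F)$, and let $G$ be a sink extension of $E$. Then $\Phi$ lifts to a Morita equivalence from $L(G)$ to $L(H)$ for some sink extension $H$ of $F$.
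\end{thm}

\begin{proof}
Suppose first that $\Phi$ is induced by an isomorphism, and use the notation of Proposition \ref{bounded}. For each $z\in Z$, part (3) gives an isomorphism of left $R'$-modules
\[
\theta_z\colon\bigoplus_{i=1}^{k_z}R'w_{z,i}\longrightarrow\bigoplus_{r(h)=z}Ns(h),\qquad k_z\geq1.
\]
Form $H$ by adding an edge $w_{z,i}\to z$ for each $z$ and $i$. The domain of $\theta_z$ is then an open subspace of $W_z'$. By parts (1) and (2), its image is open in $W_z$ and it is a homeomorphism. It commutes with each $a\in L$ near $0$, since it extends to an $L$-linear map $\bigoplus_iLw_{z,i}\to\bigoplus_hLs(h)$. Lemma \ref{link} gives the lift.

For general $\Phi$ we use a variant of the hair construction of \cite[Theorem 3.8]{AN}. By Theorem \ref{AMPthm}(4), $\Phi(L(E))\cong\bigoplus_w(wL(F))^{m_w}$ with all $m_w\geq1$. For each $w$, subdivide one edge ending at $w$ into $m_w$ edges. The resulting graph $F'$ is irreducible and collapses to $F$. Each of the $m_w-1$ new vertices is equivalent to $w$ in $L(F')$. So the Morita equivalence from $L(E)$ to $L(F')$ determined by $\Phi$ preserves the free module of rank one, and is induced by an isomorphism. It therefore lifts to a sink extension $H'$ of $F'$. Collapsing the new vertices in $H'$ gives a sink extension $H$ of $F$, and this collapse lifts the collapse of $F'$ to $F$.
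\end{proof}

\begin{cor}\label{unimod}
Let $E,F$ be irreducible with $\det D_E,\det D_F\in\{\pm1\}$, and let $\varphi\colon L(E)\to L(F)$ be an isomorphism. Let $G$ and $H$ be any sink extensions of $E$ and $F$ with a single sink $z$. Then $\varphi$ lifts to a Morita equivalence from $L(G)$ to $L(H)$. The $K_0$-groups of these two algebras are free on $[z]$. If $[1]$ is the same multiple of $[z]$ in both, then $\varphi$ lifts to an isomorphism.
\end{cor}

\begin{proof}
By the preceding proof, $W_z$ is commensurable with the space $W_z'$ of some one-sink extension of $F$. We claim that the spaces of all such extensions are commensurable. An extension is determined by the nonzero vector $\sum_{r(h)=z}s(h)\in\mathbb N^{F^0}$. Replace one edge $h\colon w\to z$ by edges $h_f\colon s(f)\to z$, one for each $f\in F^1$ ending at $w$. The map $\alpha h_f\mapsto\alpha fh$ shows that this preserves commensurability. These replacements are the defining relations of the monoid of the reversed graph of $F$. By Theorem \ref{AMPthm}(4) that monoid has only one nonzero element, which proves the claim.

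Now apply Lemma \ref{link}. The $K_0$-groups are as stated because $D_E$ and $D_F$ are invertible, and equality of the unit classes forces $d_z=0$.
\end{proof}

For instance, drop the relation $v_1=\sum_{s(e)=v_1}ee^*$ from the presentations of $L_2$ and $L_{2-}$. The resulting relative Cohn algebras come from one-sink extensions \cite[Section 1.5]{AAS}, and both have $[1]=-[z]$. So any isomorphism $L_2\to L_{2-}$ lifts to them. This answers the lifting question of \cite{Ruiz}.

\section{Morita equivalences and equivalences of matrices}

In this section we translate between Morita equivalences and integer matrices. The two directions are Proposition \ref{realize} and Theorem \ref{necessary}. They differ only by one sign for each irreducible component.

\begin{defn}
Let $E$ and $F$ be tidy. Suppose that their posets of components have been identified in a way that preserves the three types. A matrix whose row and column indices are labelled by components is \emph{blocked} if its $(c,d)$ block is zero unless $c\geq d$. A subscript $c$ denotes the diagonal block at $c$.

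An \emph{equivalence} from $E$ to $F$ consists of such an identification and a pair $(\tV,\tU)$ of blocked integer matrices, with diagonal blocks invertible over $\Z$, such that
\[
(D_E\oplus I)\,\tU=\tV\,(D_F\oplus I).
\]
Here the identity matrices may have any size and any labels. The \emph{sign} at $c$ is $\det\tU_c\det\tV_c$, the indices being ordered in the same way for both matrices.

The matrix $\tU$ induces isomorphisms $K_0(L(E))\to K_0(L(F))$ and $\coker D_{E,c}\to\coker D_{F,c}$, and $\tV$ induces isomorphisms $\ker D_{E,c}\to\ker D_{F,c}$. If $c$ is a sink or a loop, the last two maps are automorphisms of $\Z$. The equivalence is \emph{admissible} if both are the identity for every such $c$. It is \emph{special} if, in addition, all its signs are $+1$.
\end{defn}

Equivalences can be inverted, and composed after padding by identity matrices; signs multiply. The sign at $c$ depends only on the induced maps on $\ker D_{E,c}$ and $\coker D_{E,c}$. Indeed, if a self-equivalence induces the identity on both, then $\det\tV_c$ and $\det\tU_c$ both equal the determinant of the induced automorphism of the image of $D_{E,c}\oplus I$. In particular, an admissible equivalence has sign $+1$ at sinks and loops.

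\begin{exas}\label{splicematrix}
Let $E$ be tidy and let $E_-$ be its splice at a vertex $u$ of the component $c$. In $D_{E_-}$, subtract row $v_2$ from row $u$ and column $v_2$ from column $u$. The result is $D_E\oplus\left(\begin{smallmatrix}0&-1\\-1&0\end{smallmatrix}\right)$. So there is an admissible equivalence from $E$ to $E_-$, with sign $-1$ at $c$ and $+1$ elsewhere, which sends $[v]$ to $[v]$ for all $v\in E^0$. In particular, $\det D_{E_2}=-1$ and $\det D_{E_{2-}}=1$.
\end{exas}

For $i\neq j$, let $\mathsf E_{ij}$ be the identity matrix with an additional $1$ in position $(i,j)$.

\begin{thm}[{Boyle \cite[Theorems 3.1 and 3.3]{Boyle}}]\label{boyle}
After padding, a special equivalence from $E$ to $F$ is a composite of steps
\[
I-A\longmapsto\mathsf E_{ij}(I-A),\qquad I-A\longmapsto(I-A)\mathsf E_{ij}
\]
and their inverses, where $A$ is a nonnegative blocked integer matrix with $A(i,j)>0$. These steps give a flow equivalence between the edge shifts of $E^\circ$ and $F^\circ$ which respects the identification of components.
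\end{thm}

Boyle assumes that $\det\tU_c=\det\tV_c=1$. If both are $-1$, we pad both matrices with a diagonal entry $-1$ labelled $c$. This changes none of the induced maps. The first part of the next result is essentially in \cite{ERRS2}.

\begin{prop}\label{realize}
Suppose that there is a special equivalence from $E$ to $F$. Then $E\sim_MF$, and the induced isomorphism of $K_0$-groups comes from a Morita equivalence.
\end{prop}

\begin{proof}
Up to isotopy, the flow equivalence in Theorem \ref{boyle} is a composite of in-splittings, out-splittings, subdivisions of edges and their inverses, through graphs without sinks or sources \cite{PS,LM,BCE}. The added loops of $E^\circ$ correspond, in each intermediate graph $X$, to certain cycles without exits. Let $X^\bullet$ be obtained by contracting each of these cycles to a sink.

A step away from these cycles changes $X^\bullet$ by a step of the same kind. A subdivision or out-splitting on one of them does not change $X^\bullet$. An in-splitting on one of them creates vertices off the cycle, each emitting a single edge into the cycle, and collapsing these vertices restores $X^\bullet$. Hence $E\sim_MF$.

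For a nonnegative matrix $A$, consider the category of families $(M_i)$ as in Remark \ref{modules}, but with a bijection $M_i\to\bigoplus_kM_k^{A(i,k)}$ at every index $i$. For $A=A_{E^\circ}\oplus0$ this is the category of right $L(E^\circ)$-modules. Each step in Theorem \ref{boyle} gives an equivalence of such categories. For the row operation, keep the spaces, and use the bijection at $j$ to expand one copy of $M_j$ in the bijection at $i$. For the column operation, write the bijection at $i$ as $M_i\cong M_j\oplus M_i'$. Take $M_i'$ as the new space at $i$, and substitute $M_j\oplus M_i'$ for every occurrence of $M_i$. On the classes of the projective objects representing the spaces, these equivalences act by $I$ and $\mathsf E_{ij}$ respectively. So we obtain a Morita equivalence from $L(E^\circ)$ to $L(F^\circ)$ which respects components and acts on $K_0$ by $\tU$.

For a sink $z$ of $E$, this equivalence sends $zL(E^\circ)$ to $zL(F^\circ)$. It acts on the endomorphism ring $K[x,x^{-1}]$ by an automorphism. Any such automorphism extends to $L(F^\circ)$, fixing all other generators, so we may assume that it is the identity. The equivalence then restricts to the modules on which each added loop acts as the identity of $M_z$. These are the $L(E)$-modules and the $L(F)$-modules, and the action on $K_0$ is still given by $\tU$.
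\end{proof}

For the converse we need a concrete description of $K_1$. Let $\mathcal K(E)$ be the abelian group generated by symbols $[x]$, for isomorphisms $x\colon P_a\to P_b$. The relations are $[xy]=[x]+[y]$, $[x\oplus y]=[x]+[y]$, and $[x]=0$ if the entries of $x$ lie in the span of the vertices. For a regular vertex $v$, the edges leaving $v$ form an isomorphism $\rho_v\colon\bigoplus_{s(e)=v}r(e)L(E)\to vL(E)$. Let $\overline K_1$ be $K_1$ modulo the classes of scalar automorphisms of projective modules. It is functorial for Morita equivalences.

\begin{lem}\label{relK}
The group $\mathcal K(E)$ is free on the classes $[\rho_v]$. The map $\mathcal K(E)\to\Z^{E^0}$ given by $[x]\mapsto\sum b_j-\sum a_i$ sends $[\rho_v]$ to row $v$ of $D_E$, and its kernel is $\overline K_1(L(E))$.
\end{lem}

\begin{proof}
The group $\mathcal K(E)$ is the relative $K_0$-group of the inclusion $K^{E^0}\to L(E)$. So there is an exact sequence \cite[Chapter VII, \S5]{Bass}
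\[
0\to\overline K_1(L(E))\to\mathcal K(E)\to\Z^{E^0}\to K_0(L(E))\to0.
\]
By \cite{ABC}, $\overline K_1(L(E))$ is isomorphic to the kernel of the matrix formed by the regular rows of $D_E$. Hence $\mathcal K(E)$ is free abelian, and its rank is the number of regular vertices.

Put $R_a=\bigoplus_ia_iKE\subseteq P_a$. Every element of $L(E)$ multiplies all sufficiently long paths into $KE$. So $\Lambda=R_bv\cap xR_av$ has finite codimension in both $R_bv$ and $xR_av$. The formula
\[
\deg_v[x]=\dim(R_bv/\Lambda)-\dim(xR_av/\Lambda)
\]
defines a homomorphism $\mathcal K(E)\to\Z$ with $\deg_v[\rho_u]=\delta_{u,v}$. Thus the $[\rho_v]$ freely generate a direct summand of full rank, and the lemma follows.
\end{proof}

Let $\Phi$ be a Morita equivalence from $L(E)$ to $L(F)$, where $E$ and $F$ are tidy. By Theorem \ref{AMPthm}(3) it identifies the lattices of hereditary sets, and hence the posets of components. Let $c$ be a component, regarded as a subgraph $E_c$, and let $E_{\leq c}$ be the subgraph reachable from it. Then $L(E_{\leq c})$ is a corner of $L(E)$, and $\proj L(E_{\leq c})$ is the full subcategory belonging to the corresponding order ideal. Dividing by the morphisms that factor through modules $P_a$, with all $a_i$ strictly below $c$, gives $\proj L(E_c)$. So $\Phi$ induces Morita equivalences $\Phi_c$ from $L(E_c)$ to $L(F_c)$. According to the type of $c$, these algebras are $K$, $K[x,x^{-1}]$, or purely infinite simple. Hence types are preserved.

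For each $v\in E^0$ choose an isomorphism $\Phi(vL(E))\cong P_{a(v)}$, and let $U(v,w)$ be the number of occurrences of $w$ in $a(v)$. With these choices $\Phi$ induces a homomorphism $\mathcal K(E)\to\mathcal K(F)$; here we use that $\Phi$ is $K$-linear. Let $V$ be its matrix in the bases $[\rho_v]$, extended by the identity on the sinks. By Lemma \ref{relK},
\begin{equation}\label{chain}
D_EU=VD_F.
\end{equation}
Restricting to the subgraphs $E_{\leq c}$ shows that $U$ and $V$ are blocked. Passing to quotients shows that $U_c,V_c$ are the corresponding matrices for $\Phi_c$. At a sink both equal $1$. At any other component they induce $K_0(\Phi_c)$ on $\coker D_{E,c}$ and $\overline K_1(\Phi_c)$ on $\ker D_{E,c}$, and these maps are isomorphisms.

\begin{lem}\label{stabilize}
There are blocked integer matrices $S,T$ with $D_ES+VT=I$. For any such $S$ and $T$, the matrices
\[
\tU=\begin{pmatrix}U&S\\-D_F&T\end{pmatrix},\qquad \tV=\begin{pmatrix}V&D_ES\\-I&T\end{pmatrix}
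\]
form an equivalence from $E$ to $F$. It induces the same maps on kernels and cokernels as $V$ and $U$.
\end{lem}

\begin{proof}
Let $c$ have $n$ vertices in $E$ and $m$ in $F$. Since $V_c$ and $U_c$ induce isomorphisms on the kernel and cokernel, the mapping cone
\[
0\to\Z^n\xrightarrow{\ (D_{E,c}\ \ V_c)\ }\Z^{n+m}\xrightarrow{\ \binom{U_c}{-D_{F,c}}\ }\Z^m\to0
\]
is exact. It splits, so there are block diagonal $S_0,T_0$ for which $Q=D_ES_0+VT_0$ has identity diagonal blocks. Take $S=S_0Q^{-1}$ and $T=T_0Q^{-1}$.

For any $S,T$ as stated, the two block columns of $\tU_c$ are the surjection in this sequence and a retraction of the injection. So $\tU_c$ is invertible. Adding $V_c$ times the second block row of $\tV_c$ to the first gives $\left(\begin{smallmatrix}0&I\\-I&T_c\end{smallmatrix}\right)$, so
\begin{equation}\label{detV}
\det\tV_c=(-1)^{m+mn}.
\end{equation}
The identity $(D_E\oplus I)\tU=\tV(D_F\oplus I)$ follows from \eqref{chain}. The last assertion is read off from the upper left corners.
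\end{proof}

We write $\sgn\Phi_c$ for the sign of this equivalence at $c$. It depends only on $\Phi_c$, since it is determined by the maps on the kernel and cokernel. If $c$ is a loop, then $U_c=1$, and $\Phi_c$ is given by an automorphism $x\mapsto\lambda x^{V_c}$ of $K[x,x^{-1}]$, where $V_c=\pm1$.

\begin{lem}\label{loops}
If $c$ is a loop with an exit, then $V_c=1$.
\end{lem}

\begin{proof}
Let the loop be $x$ at $v$ in $E$, and $y$ at $w$ in $F$. We have $\Phi(vL(E))\cong wL(F)\oplus P_a$ with all $a_i$ strictly below $c$. So $\Phi$ identifies $vL(E)v$ with $\operatorname{End}(wL(F)\oplus P_a)$. Let $d$ correspond to $y^*\oplus0$, and let $\mathcal I$ be the ideal of endomorphisms which factor through modules strictly below $c$.

In $vL(E)v$, this ideal is spanned by the $\alpha\beta^*$ in which $\alpha$ and $\beta$ start at $v$ and leave the loop. Hence each $t\in\mathcal I$ satisfies $tx^k=0$ for large $k$. The same description in $F$ shows that $d^jt=0$ for large $j$.

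Suppose that $V_c=-1$. Then $d=\mu x+t_0$ with $\mu\in K^\times$ and $t_0\in\mathcal I$. Choose $k$ with $t_0x^k=0$, let $f$ be an exit of $x$, and put $t=x^kff^*\in\mathcal I$. Then $d^jt=\mu^jx^{j+k}ff^*\neq0$ for all $j$, a contradiction.
\end{proof}

\begin{thm}\label{necessary}
Let $\Phi$ be a Morita equivalence from $L(E)$ to $L(F)$, where $E$ and $F$ are tidy. Then $K_0(\Phi)$ is induced by an admissible equivalence whose sign at each irreducible component $c$ is $\sgn\Phi_c$.
\end{thm}

\begin{proof}
If $y$ is a loop of $F$ without an exit, then interchanging $y$ and $y^*$ defines an automorphism of $L(F)$. It acts trivially on $K_0$ and on the other components. After composing with such automorphisms, Lemma \ref{loops} allows us to assume that $V_c=1$ at every loop. Now apply Lemma \ref{stabilize}.
\end{proof}

\section{The classification of Leavitt path algebras of finite graphs}

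It remains to determine which signs can occur at irreducible components. We show that all of them occur if $L_2\cong L_{2-}$, and that otherwise only $+1$ occurs. Both proofs lift to a sink extension and then attach edges to the sinks.

\begin{lem}\label{glue}
Let $Z$ be a set of sinks common to graphs $G$ and $H$. For $z\in Z$, let $a(z)$ and $b(z)$ be nonempty lists of vertices of $G$ and $H$. Form $X$ from $G$ by adding an edge from each $z$ to each entry of $a(z)$, and form $Y$ from $H$ and the lists $b(z)$ in the same way. Suppose that a Morita equivalence from $L(G)$ to $L(H)$ sends $zL(G)$ to $zL(H)$ and $P_{a(z)}$ to $P_{b(z)}$, up to isomorphism, for all $z\in Z$. Then it extends to a Morita equivalence from $L(X)$ to $L(Y)$.
\end{lem}

\begin{proof}
By Remark \ref{modules}, a right $L(X)$-module is a right $L(G)$-module $M$ with linear bijections $\operatorname{Hom}(zL(G),M)\to\operatorname{Hom}(P_{a(z)},M)$ for $z\in Z$. The given equivalence carries such data to the corresponding data for $Y$.
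\end{proof}

\begin{prop}\label{splice}
Suppose that $L_2\cong L_{2-}$, and let $X_-$ be a Cuntz splice of a graph $X$. Then $L(X)$ and $L(X_-)$ are Morita equivalent. If $X$ is tidy, the equivalence can be chosen to send $[v]$ to $[v]$ in $K_0$ for all $v\in X^0$.
\end{prop}

\begin{proof}
Let the splice be at $u$. Collapsing outside the component of $u$ commutes with splicing at $u$, so we may assume that $X$ is tidy. Let $X_{--}$ be the splice of $X_-$ at $v_1$. Two applications of Example \ref{splicematrix} give a special equivalence from $X$ to $X_{--}$. By Proposition \ref{realize}, it suffices to find a Morita equivalence from $L(X_-)$ to $L(X_{--})$ which sends $[v]$ to $[v]$ for $v\in X^0$.

Let $G$ and $H$ be obtained from $E_2$ and $E_{2-}$ by adding a sink $u$ and an edge $v_1\to u$. By Corollary \ref{unimod}, some Morita equivalence from $L(G)$ to $L(H)$ sends $uL(G)$ to $uL(H)$. In both algebras the module at $v_1$ is a generator, and its class in $K_0$ is zero by the relation at $v_2$. So Theorem \ref{AMPthm}(2) shows that $v_1L(G)$ is sent to $v_1L(H)$.

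Add the other vertices of $X$ to both graphs as isolated vertices. Then use Lemma \ref{glue} to add the edges of $X$ and the edge $u\to v_1$. The resulting graphs are $X_-$ and $X_{--}$.
\end{proof}

\begin{prop}\label{negative}
Let $E$ and $F$ be irreducible. If some Morita equivalence $\Phi$ from $L(E)$ to $L(F)$ has $\sgn\Phi=-1$, then $L_2\cong L_{2-}$.
\end{prop}

\begin{proof}
Let $n=|E^0|$ and $m=|F^0|$. Form $G$ by adding a sink $z_v$ and an edge $v\to z_v$ for each $v\in E^0$. By Theorem \ref{lifting}, $\Phi$ lifts to a Morita equivalence from $L(G)$ to $L(H)$ for a sink extension $H$ of $F$. Let $T$ be the $m\times n$ matrix counting the edges from $F^0$ to the sinks. For the lift, the regular rows of \eqref{chain} read
\[
\begin{pmatrix}D_E&-I\end{pmatrix}\begin{pmatrix}U&S\\0&I\end{pmatrix}=V\begin{pmatrix}D_F&-T\end{pmatrix}.
\]
Here $U,V$ are matrices for $\Phi$, and row $v$ of the nonnegative matrix $(U\ \ S)$ describes the image of $vL(G)$. In particular $D_ES+VT=I$. So we may compute $\sgn\Phi$ from Lemma \ref{stabilize} with these $S$ and $T$.

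Form $X$ from $G$ by adding, at each $z_v$, a loop and an edge to $v$. Form $Y$ from $H$ by adding, at each $z_v$, a loop and the edges prescribed by row $v$ of $(U\ \ S)$. Both graphs are irreducible, since $U$ has no zero row. By Lemma \ref{glue}, $L(X)$ and $L(Y)$ are Morita equivalent. We have
\[
D_X=\begin{pmatrix}D_E&-I\\-I&0\end{pmatrix},\qquad D_Y=\begin{pmatrix}D_F&-T\\-U&-S\end{pmatrix}.
\]
Thus $\det D_X=(-1)^n$. Interchanging the block rows of $-D_Y$ gives $\tU$, so $\det D_Y=(-1)^{m+n+mn}\det\tU$. By \eqref{detV},
\[
\det D_X\det D_Y=\det\tV\det\tU=\sgn\Phi=-1.
\]

Two irreducible graphs whose matrices $D,D'$ have the same determinant $\pm1$ admit a special equivalence: pad to equal size, and take $\tV=I$ and $\tU=D^{-1}D'$. By Proposition \ref{realize}, one of $X,Y$ is therefore move equivalent to $E_2$ and the other to $E_{2-}$. So $L_{2-}$ is the endomorphism ring of a nonzero object of $\proj L_2$. By Theorem \ref{AMPthm}(4), that object is isomorphic to $L_2$.
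\end{proof}

We now assemble the classification. For arbitrary graphs $E$ and $F$, choose tidy graphs $E'$ and $F'$ obtained from them by collapsing. Let $\mathbf 1_E\in K_0(L(E'))$ and $\mathbf 1_F\in K_0(L(F'))$ be the images of the unit classes of $L(E)$ and $L(F)$.

\begin{thm}\label{main}
Let $K$ be any field, and let $E$ and $F$ be finite graphs.
\begin{enumerate}
\item Suppose that $L_2\not\cong L_{2-}$ over $K$. Then the following are equivalent:
\begin{enumerate}
\item $L_K(E)$ and $L_K(F)$ are Morita equivalent;
\item there is a special equivalence from $E'$ to $F'$;
\item $E\sim_MF$.
\end{enumerate}
Moreover, $L_K(E)\cong L_K(F)$ if and only if some special equivalence sends $\mathbf 1_E$ to $\mathbf 1_F$.
\item Suppose that $L_2\cong L_{2-}$ over $K$. Then the same statements hold with ``admissible'' in place of ``special'' and $\sim_C$ in place of $\sim_M$.
\end{enumerate}
In particular, over every field, Morita equivalence implies $E\sim_CF$.
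\end{thm}

\begin{proof}
(1) By Theorem \ref{necessary} and Proposition \ref{negative}, every Morita equivalence from $L(E')$ to $L(F')$ induces the same map on $K_0$ as a special equivalence. So (a) implies (b). Proposition \ref{realize} shows that (b) implies (c), and that the map on $K_0$ of each special equivalence comes from a Morita equivalence. We have already recalled that (c) implies (a).

(2) Theorem \ref{necessary} gives (a)$\Rightarrow$(b), again with the same map on $K_0$. Given an admissible equivalence, let $F''$ be obtained by splicing $F'$ once in each component where the sign is $-1$. Composing with the equivalences of Example \ref{splicematrix} gives a special equivalence from $E'$ to $F''$. Hence $E'\sim_MF''$, and so $E\sim_CF$. By Propositions \ref{realize} and \ref{splice}, the map on $K_0$ of the given equivalence comes from a Morita equivalence. Proposition \ref{splice} also gives (c)$\Rightarrow$(a).

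In each case, then, Morita equivalences and equivalences of the stated kind induce the same set of isomorphisms on $K_0$. By Theorem \ref{AMPthm}(2), $L(E)\cong L(F)$ exactly when some Morita equivalence sends $\mathbf 1_E$ to $\mathbf 1_F$. This proves the statements about isomorphism.
\end{proof}

\begin{cor}\label{KP}
The algebraic Kirchberg--Phillips question has a positive answer over $K$ if and only if $L_2\cong L_{2-}$ over $K$. Otherwise $(K_0,[1],\det(I-A_E))$ is a complete isomorphism invariant of the purely infinite simple algebras $L_K(E)$ with $E$ finite.
\end{cor}

\begin{proof}
Let $L(E)$ and $L(F)$ be purely infinite simple with isomorphic pointed $K_0$-groups. Their determinants agree up to sign. By \cite[Theorems 1.25 and 2.5]{ALPS}, they are Morita equivalent if the determinants are equal, and they are isomorphic if they are Morita equivalent. If $L_2\cong L_{2-}$, Proposition \ref{splice} lets us correct the sign by a splice, so $L(E)\cong L(F)$.

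If $L_2\not\cong L_{2-}$, this pair is a counterexample. In that case the determinant is a Morita invariant by Theorem \ref{main}(1), since the moves preserve it \cite{PS}.
\end{proof}

Abrams and Tomforde \cite{AT} conjectured that isomorphism, or Morita equivalence, of complex Leavitt path algebras implies the same for the graph $C^*$-algebras. This was proved for graphs with finitely many vertices in \cite{ERRS3}. Both converses are false, whichever case of Theorem \ref{main} holds.

\begin{thm}\label{counter}
Let $E$ and $F$ be the graphs with
\[
A_E=\begin{pmatrix}1&0&1\\0&1&1\\0&0&4\end{pmatrix},\qquad A_F=\begin{pmatrix}1&0&1\\0&1&2\\0&0&4\end{pmatrix}.
\]
Then $C^*(E)\cong C^*(F)$, but $L_K(E)$ and $L_K(F)$ are not Morita equivalent for any field $K$. Moreover, over every field, Move \textup{(P)} of \cite{ERRS3} can change the Morita equivalence class of a Leavitt path algebra.
\end{thm}

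\begin{proof}
We have $D_E=\tV D_F$ with $\tV=\left(\begin{smallmatrix}1&0&0\\0&-1&1\\0&0&1\end{smallmatrix}\right)$. The equivalence $(\tV,I)$ induces an isomorphism of the reduced filtered $K$-theories of the two $C^*$-algebras. It fixes the classes of the vertices, so it preserves the order and the unit class. Hence $C^*(E)\cong C^*(F)$ by \cite[Section 3]{ERRS3}.

Suppose that the Leavitt path algebras are Morita equivalent. By the symmetry of $E$, we may assume that the components are matched in the displayed order. Lemma \ref{loops} gives $V_{11}=V_{22}=1$. The first two entries in the last column of \eqref{chain} then say that
\[
U_{33}=1+3V_{13}\quad\text{and}\quad U_{33}=2+3V_{23},
\]
which is impossible.

Finally, \cite[Section 1.2]{ERRS3} exhibits a finite graph whose Cuntz move equivalence class is changed by Move (P). The last assertion of Theorem \ref{main} applies to it.
\end{proof}

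We end with three remarks.

\begin{rem}\label{rings}
The statements about the existence of Morita equivalences and isomorphisms also hold for rings. Indeed, for tidy $E$, the indecomposable ring factors of $L(E)$ are the algebras of the connected pieces of $E$, by Theorem \ref{AMPthm}(3). Each has center $K$ or $K[x,x^{-1}]$ \cite{center}, and in either ring $K$ is the largest subfield. So a Morita equivalence of rings is semilinear on each factor. Composing with an automorphism of the coefficients makes it $K$-linear and does not change its action on $K_0$.
\end{rem}

\begin{rem}
If $E$ has no irreducible component, then neither does any graph move equivalent to it, and no splice is possible. For these graphs the two cases of Theorem \ref{main} coincide, so the classification is unconditional and independent of $K$.

For general graphs, the existence of a special equivalence is decidable by Boyle and Steinberg \cite{BS}. By Example \ref{splicematrix}, so is the existence of an admissible one. Hence over each field Morita equivalence of Leavitt path algebras of finite graphs is decided by one of two explicit algorithms.
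\end{rem}

\begin{rem}
We have not determined which of the two algorithms is the correct one for a given field. Proposition \ref{bounded} restricts every isomorphism $L_2\to L_{2-}$, but it does not exclude one. By Theorem \ref{main}, constructing or excluding such an isomorphism over $K$ would complete the classification for all finite graphs over $K$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{A} G. Abrams, Leavitt path algebras: the first decade, \emph{Bull. Math. Sci.} \textbf{5} (2015), 59--120.

\bibitem{AALP} G. Abrams, P. N. \'Anh, A. Louly, and E. Pardo, The classification question for Leavitt path algebras, \emph{J. Algebra} \textbf{320} (2008), 1983--2026.

\bibitem{AAS} G. Abrams, P. Ara, and M. Siles Molina, \emph{Leavitt path algebras}, Lecture Notes in Mathematics 2191, Springer, 2017.

\bibitem{AAP} G. Abrams and G. Aranda Pino, The Leavitt path algebra of a graph, \emph{J. Algebra} \textbf{293} (2005), 319--334.

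\bibitem{ALPS} G. Abrams, A. Louly, E. Pardo, and C. Smith, Flow invariants in the classification of Leavitt path algebras, \emph{J. Algebra} \textbf{333} (2011), 202--231.

\bibitem{AN} G. Abrams and T. G. Nam, Corners of Leavitt path algebras of finite graphs are Leavitt path algebras, arXiv:1902.03641.

\bibitem{AT} G. Abrams and M. Tomforde, Isomorphism and Morita equivalence of graph algebras, \emph{Trans. Amer. Math. Soc.} \textbf{363} (2011), 3733--3767.

\bibitem{ABC} P. Ara, M. Brustenga, and G. Corti\~nas, $K$-theory of Leavitt path algebras, \emph{M\"unster J. Math.} \textbf{2} (2009), 5--33.

\bibitem{AMP} P. Ara, M. A. Moreno, and E. Pardo, Nonstable $K$-theory for graph algebras, \emph{Algebr. Represent. Theory} \textbf{10} (2007), 157--178.

\bibitem{Bass} H. Bass, \emph{Algebraic $K$-theory}, W. A. Benjamin, 1968.

\bibitem{BD} B. Bilich and A. Dor-On, Graded classification of Leavitt path algebras in terms of strong shift equivalence, arXiv:2609.11834.

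\bibitem{Boyle} M. Boyle, Flow equivalence of shifts of finite type via positive factorizations, \emph{Pacific J. Math.} \textbf{204} (2002), 273--317.

\bibitem{BCE} M. Boyle, T. M. Carlsen, and S. Eilers, Flow equivalence and isotopy for subshifts, \emph{Dyn. Syst.} \textbf{32} (2017), 305--325.

\bibitem{BH} M. Boyle and D. Huang, Poset block equivalence of integral matrices, \emph{Trans. Amer. Math. Soc.} \textbf{355} (2003), 3861--3886.

\bibitem{BS} M. Boyle and B. Steinberg, Decidability of flow equivalence and isomorphism problems for graph $C^*$-algebras and quiver representations, arXiv:1812.04555.

\bibitem{center} M. G. Corrales Garc\'ia, D. Mart\'in Barquero, C. Mart\'in Gonz\'alez, M. Siles Molina, and J. F. Solanilla Hern\'andez, Extreme cycles. The center of a Leavitt path algebra, \emph{Publ. Mat.} \textbf{60} (2016), 235--263.

\bibitem{CH} G. Corti\~nas and R. Hazrat, Classification conjectures for Leavitt path algebras, arXiv:2401.04262.

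\bibitem{CM} G. Corti\~nas and D. Montero, Homotopy classification of Leavitt path algebras, \emph{Adv. Math.} \textbf{362} (2020), 106961.

\bibitem{DD} W. Dicks and M. J. Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

\bibitem{Ef} A. I. Efimov, Categorical formal punctured neighborhood of infinity, I, arXiv:1711.00756.

\bibitem{ERRS1} S. Eilers, G. Restorff, E. Ruiz, and A. P. W. S\o rensen, Invariance of the Cuntz splice, \emph{Math. Ann.} \textbf{369} (2017), 1061--1080.

\bibitem{ERRS2} S. Eilers, G. Restorff, E. Ruiz, and A. P. W. S\o rensen, Geometric classification of graph $C^*$-algebras over finite graphs, \emph{Canad. J. Math.} \textbf{70} (2018), 294--353.

\bibitem{ERRS3} S. Eilers, G. Restorff, E. Ruiz, and A. P. W. S\o rensen, The complete classification of unital graph $C^*$-algebras: geometric and strong, \emph{Duke Math. J.} \textbf{170} (2021), 2421--2517; arXiv:1611.07120.

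\bibitem{Green} E. L. Green, Multiplicative bases, Gr\"obner bases, and right Gr\"obner bases, \emph{J. Symbolic Comput.} \textbf{29} (2000), 601--623.

\bibitem{JS} R. Johansen and A. P. W. S\o rensen, The Cuntz splice does not preserve $*$-isomorphism of Leavitt path algebras over $\Z$, \emph{J. Pure Appl. Algebra} \textbf{220} (2016), 3966--3983.

\bibitem{LM} D. Lind and B. Marcus, \emph{An introduction to symbolic dynamics and coding}, Cambridge University Press, 1995.

\bibitem{PS} B. Parry and D. Sullivan, A topological invariant of flows on $1$-dimensional spaces, \emph{Topology} \textbf{14} (1975), 297--299.

\bibitem{Ror} M. R\o rdam, Classification of Cuntz--Krieger algebras, \emph{$K$-Theory} \textbf{9} (1995), 31--58.

\bibitem{Ruiz} E. Ruiz, The algebraic Kirchberg--Phillips question for Leavitt path algebras, arXiv:2407.19067.

\end{thebibliography}

\end{document}
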